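\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thesubsubsection}{\thesubsection\alph{subsubsection}}
\renewcommand{\subsubsection}[1]{\par\medskip\noindent\refstepcounter{subsubsection}{\bf (\thesubsubsection) #1.}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RT}{\mathit{RT}}
\newcommand{\half}{{\textstyle\frac12}}

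\begin{document}
\title[Quantum invariants]{Quantum invariants, Fourier-Laplace transform, and finite-dimensional Landau-Ginzburg models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the $SU(2)$ Reshetikhin-Turaev invariants of a closed three-manifold, or the Kashaev invariants of a knot, as a sequence indexed by the level. We prove that its Fourier-Laplace transform continues analytically outside a set which is finite up to periods, and has regular singularities with quasi-unipotent monodromy. Hence these invariants always have complete asymptotic expansions. This was conjectured by Garoufalidis, who also predicted the position of the singularities; that further prediction remains open. The ingredients are: a sequence of finite-dimensional exponential integrals; a gradient estimate which is uniform along that sequence; and a regularity theorem for the resulting periods.
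\end{abstract}
\maketitle

\section{Introduction}

\subsection{The invariants}
Let $M$ be a closed oriented three-manifold, and $\RT_N(M)$ its $SU(2)$ Reshetikhin-Turaev invariant at the root of unity $e^{2\pi i/N}$ \cite{RT,KM}. For a knot $\cK\subset S^3$, let $\langle\cK\rangle_N$ be the Kashaev invariant \cite{Kashaev,MM}. The behaviour of these numbers as $N\to\infty$ is the subject of Witten's asymptotic expansion conjecture \cite{Witten,Andersen} and of the volume conjecture. If $Z(N)$ is either sequence, that behaviour is encoded in the singularities of the Fourier-Laplace transform
\begin{equation}
\hat Z(t)=\sum_{N} Z(N)e^{-Nt},\qquad \re t\gg0 .
\end{equation}
We say that a function is of \emph{Nilsson type} at $s\in\C$ if, near that point, it is a finite sum
\begin{equation}\label{eq:nilsson}
\sum_{\beta\in\Q,\;k\geq0}(t-s)^\beta\log(t-s)^k\,g_{\beta,k}(t),\qquad g_{\beta,k}\text{ holomorphic at }s.
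\end{equation}
In other words, it has a regular singularity with quasi-unipotent monodromy.

\begin{conjecture}[Garoufalidis \cite{G1}]\label{conj}
(i) $\hat Z$ continues analytically along every path in $\C\setminus S$, where $S$ is a finite union of cosets of $2\pi i\Z$.

(ii) Every branch obtained in this way is of Nilsson type at each point of $S$.

(iii) One can take $S$ to consist of the (suitably normalized) Chern-Simons invariants of flat $SL_2(\C)$-connections.
\end{conjecture}

Parts (i) and (ii) imply that $Z(N)$ has an asymptotic expansion, and (iii) says which exponentials occur in it. A version for general $q$-hypergeometric multisums, going back to a question of Kontsevich, is discussed in \cite{G2}. Earlier work falls into three groups.
\begin{itemize}\itemsep.5em
\item One can evaluate the invariants in closed form. This gives expansions for lens spaces, torus bundles and Seifert homology spheres \cite{Jeffrey,LR}. Analytic continuation has been studied in the same way \cite{CG,AM}.
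\item Geometric quantization gives expansions for classes of mapping tori and Dehn fillings \cite{Andersen,AP,CM}, under assumptions on the moduli space of flat connections.
\item One can convert the state sum into an integral and find a good contour by hand, as Ohtsuki did for $5_2$ \cite{Ohtsuki}. For the related state integrals, Fantini and Wheeler \cite{FW} used steepest descent to prove Borel summability for $4_1$ and $5_2$. The general connection between resurgence and exponential integrals is developed in \cite{Pham,KS}.
\end{itemize}
To our knowledge, even the existence of an asymptotic expansion was not known for general $M$ or $\cK$. The analogous problem for balanced multisums of ordinary factorials is solved in \cite{G3}.

\subsection{Results and strategy}
For $0\le k<N$ put $\{k\}!=\prod_{j=1}^k2\sin(\pi j/N)$. By a \emph{$q$-hypergeometric sum} we mean a finite linear combination of sequences
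\begin{equation}\label{eq:general}
N^\kappa\sum_k e^{2\pi iP(k,N)/N}\prod_j\big(\{\ell_j(k,N)\}!\big)^{\varepsilon_j}.
\end{equation}
Here $\kappa\in\half\Z$ and $\varepsilon_j\in\{0,\pm1\}$; $P$ is a rational polynomial of degree $\le2$; the finitely many $\ell_j$ are affine functions with integer coefficients; and $k$ runs over those points of $\{0,\dots,N-1\}^m$ where $0\le \ell_j<N$ for all $j$. Both $\RT_N(M)$ and $\langle\cK\rangle_N$ are of this kind.

\begin{theorem}\label{th:main}
Parts (i) and (ii) of Conjecture \ref{conj} hold for every $q$-hypergeometric sum; in particular, for every closed oriented three-manifold and every knot. Moreover, for each $s\in S$, the number $2\pi\re s$ is the Bloch-Wigner regulator of an element of the Bloch group $\mathcal B(\bar\Q)\otimes\Q$.
\end{theorem}

Call a \emph{Nilsson series} a formal sum $\sum a_{\beta,k}N^\beta(\log N)^k$, where $k$ is bounded, and the $\beta\in\Q$ are bounded above and have a common denominator.

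\begin{corollary}\label{cor:rt}
For every $M$ there are $c_1,\dots,c_m\in\R/\Z$ and Nilsson series $\Phi_1,\dots,\Phi_m$ such that, to all orders in $1/N$,
\[
\RT_N(M)\sim\sum_j e^{2\pi ic_jN}\Phi_j(N).
\]
\end{corollary}

\begin{corollary}\label{cor:knot}
For every $\cK$, the growth rate $v=\limsup_N\frac{2\pi}N\log|\langle\cK\rangle_N|$ is either $-\infty$ or the Bloch-Wigner regulator of an element of $\mathcal B(\bar\Q)\otimes\Q$. In the second case, $e^{-vN/2\pi}\langle\cK\rangle_N$ has a nonzero expansion of the form given in Corollary \ref{cor:rt}.
\end{corollary}

The method also applies to the formal Gaussian integrals of quantum dilogarithms introduced by Dimofte-Garoufalidis \cite{DG}, whose resurgence is conjectured in \cite{GGM}. We recall their form in Section \ref{subsec:perturbative}.

\begin{theorem}\label{th:pert}
The Borel transform of such a series continues analytically along every path which avoids a certain finite union of cosets of $2\pi i\Z$. All its singularities are of Nilsson type.
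\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj}(iii). We do not show that the $c_j$ are Chern-Simons invariants of $M$, that logarithms are absent, or that $v$ is the volume of the knot complement. Theorem \ref{th:pert} makes no claim about growth at infinity. It may overlap with work announced by Andersen, Fantini, Kontsevich and Wheeler on state integrals, with which we have not been able to compare it.
\end{remark}

The strategy is taken from Pomerleano and Seidel's work on the quantum connection \cite{PS}. Their conclusion, exponential type with quasi-unipotent monodromy, is the analogue of Corollary \ref{cor:rt} for a differential equation. It would be classical if one had a mirror Landau-Ginzburg model. Lacking that, they construct a substitute family over the Fourier-Laplace dual line, show that only finitely many of its fibres are bad, and apply a regularity theorem to its Gauss-Manin connection. We are in a similar position, since the Chern-Simons functional lives on an infinite-dimensional space, and we go through the same three steps. Their substitute is categorical, and its regularity comes from characteristic $p$ (see \cite{PS2,Chen} for later developments); ours is analytic.
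\begin{itemize}\itemsep.5em
\item A quantum factorial is an infinite product of Gamma functions. We replace the first few factors by Euler integrals, and move the others into the amplitude. For each cutoff $K$, this yields a function $F$ on a finite-dimensional manifold $X_K$, whose periods compute $\hat Z$ (Section \ref{sec:models}).
\item None of the $X_K$ is complete, and each one only controls paths of bounded length. What makes them useful is a single set $S$ of bad values, outside which parallel transport has a speed bound independent of $K$. This set comes from a compact algebraic variety, which includes critical points at infinity (Section \ref{subsec:critical}).
\item The function $F$ is transcendental, so the classical regularity theorem does not apply. However, it is subanalytic near its critical locus, including the part at infinity. We push the cycle into that region and use the integration theory of subanalytic functions (Section \ref{sec:regularity}).
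\end{itemize}

\subsection{Conventions}\label{subsec:conv}
\begin{itemize}\itemsep.5em
\item[(a)] A \emph{symbol} is a series $a=\sum_{k\ge0}a_kh^k$, whose coefficients are functions or forms, such that the Borel transform $\tilde a=\sum a_k\tau^k/k!$ converges for small $\tau$. Formally, $a=h^{-1}\int_0^\infty e^{-\tau/h}\tilde a\,d\tau$. Products of symbols, and exponentials of symbols without constant term, are computed by convolution. These operations preserve the disc of convergence of $\tilde a$, and also the property of having at most exponential growth along $\tau\geq0$.
\item[(b)] Subanalytic means globally subanalytic. We use triangulation, Hardt triviality and the embedding theorem for definable manifolds \cite[Chapters 8--10]{vdD}, as well as Stokes' formula for subanalytic chains \cite{Paw}. A function is \emph{constructible} if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. Fibrewise integrals of constructible functions, when they converge absolutely, are constructible \cite{CLR,CMi}. A subanalytic function of one variable $\rho>0$ is a convergent Puiseux series near $0$. Hence a constructible one has the form \eqref{eq:nilsson}.
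\item[(c)] Vector fields of type $(1,0)$ are identified with real vector fields. We write $Y_x$, $Y_\tau$ for the components of $Y$ in the directions of the variables $x$, $\tau$.
\end{itemize}

\section{Dilogarithm potentials}

\subsection{Quantum factorials}

\subsubsection{Sums over a cube}
It is enough to prove Theorem \ref{th:main} for sequences $N^\kappa Z(N)$, where
\begin{equation}\label{eq:cube}
Z(N)=\sum_{k\in\{0,\dots,N-1\}^n}e^{2\pi i(NQ(x)+b(x)+c/N)}\prod_{j=1}^n(\{k_j\}!)^{\varepsilon_j},\qquad x_j=\frac{k_j+\half}N.
\end{equation}
Here $\varepsilon_j\in\{0,1\}$, and $Q,b,c$ are rational polynomials of degree at most $2,1,0$. Indeed, the identity $\{k\}!\,\{N-1-k\}!=N$ removes denominators from \eqref{eq:general}. Each $\ell_j$ can then be replaced by a new summation variable $l\in\{0,\dots,N-1\}$, at the cost of inserting
\[
\frac1{aN}\sum_{m=0}^{aN-1}e^{2\pi i\,m(l-\ell_j)/aN},
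\]
where the integer $a$ is so large that $|l-\ell_j|<aN$ always holds. Finally, one splits the range of $m$ into $a$ intervals of length $N$. From now on we fix a sum \eqref{eq:cube}.

\subsubsection{Gamma functions}
Put $\mu(w)=\log\Gamma(w+\half)-w\log w+w-\half\log2\pi$. Binet's formula says that for $\re u>0$ and $h>0$,
\begin{equation}\label{eq:binet}
\mu(u/h)=\int_0^\infty e^{-\tau/h}\,\frac{\hat\mu(\tau/u)}u\,d\tau,\qquad \hat\mu(w)=\frac1w\Big(\frac1{2\sinh(w/2)}-\frac1w\Big).
\end{equation}
For $0<x<1$, define
\[
\Lambda(x)=\int_0^x\log(2\sin\pi x')\,dx',\qquad
\Theta(x,h)=\sum_{m\ge0}\Big(\mu\big(\tfrac{x+m}h\big)-\mu\big(\tfrac{m+1-x}h\big)\Big).
\]
Write $\Theta_{>K}$ for the sum over $m>K$. We use the same notation for the asymptotic series in $h$. Let $\Delta=\{x\in\C:\dist(x,[0,1])\le\half\}$, and $z=e^{2\pi ix}$. The next statement is a form of the classical product formula for the double sine function; compare \cite{GK} for the Borel transform.

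\begin{lemma}\label{lem:gamma}
(i) For $x=(k+\half)/N$ we have $\{k\}!=\sqrt N\exp(N\Lambda(x)+\Theta(x,1/N))$.

(ii) The Borel transform of $\Theta_{>K}$ is holomorphic for $|\re x|<K/2$, $|\tau|<K$. For $x\in\Delta$ it extends along $\tau\ge0$ with polynomial growth, and its Laplace integral is the function $\Theta_{>K}$.

(iii) On $\pm\im x\ge1$, the Borel transform of $\Theta$ is a holomorphic function of $z^{\pm1}$ and $|\tau|<1$, including at $z^{\pm1}=0$.
\end{lemma}

\begin{proof}
The function $\hat\mu$ is even. It satisfies $|\hat\mu(w)-\hat\mu(0)|\le C|w|^2$ both for $|w|\le2$ and for $|\arg w|\le\pi/3$. Sum the integrands in \eqref{eq:binet} over $u\in x+\Z$. The terms $\hat\mu(0)/u$ add up to $\hat\mu(0)\pi\cot\pi x$, and the remainders are $O(|\tau|^2|u|^{-3})$. This gives (ii). It also gives (iii), since the full sum is periodic and bounded there.

For (i), the functional equation of $\Gamma$ says that
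\[
\mu(Nu+\half)-\mu(Nu-\half)=\log u-N\int_{u-1/2N}^{u+1/2N}\log u'\,du'.
\]
Sum this over $u=k/N+m$ and $u=m+1-k/N$, and use the product formula for the sine. One finds that both sides of (i) get multiplied by $2\sin(\pi k/N)$ when passing from $k-1$ to $k$. So they agree up to a positive constant. That constant is $1$, because $\Lambda$ and $\Theta$ are odd under $x\mapsto1-x$, while $\{k\}!\,\{N-1-k\}!=N$.
\end{proof}

The function $\Lambda$ continues to a multivalued function on $\C\setminus\Z$. Its branches differ by $2\pi i$ times integral affine functions. For $\pm\im x>0$, one branch is
\begin{equation}\label{eq:li}
\Lambda(x)=\pm\Big(\frac{\pi i\,x(1-x)}2-\frac{\mathrm{Li}_2(z^{\pm1})-\pi^2/6}{2\pi i}\Big).
\end{equation}
In particular, the limits of $\Lambda$ at integers lie in $\pi i\Z$.

\subsection{Critical values}\label{subsec:critical}
Fix an even $d>0$ such that $d\cdot Q$ has integer coefficients. For $J\subset\{1,\dots,n\}$, a \emph{potential on the face $J$} is a germ, in the variables $(x_j)_{j\notin J}$, of the form
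\begin{equation}\label{eq:potential}
V=2\pi i\,Q|_{x_J=0}+\sum_{j\notin J}\varepsilon_j\Lambda(x_j)+\frac{2\pi i}d\cdot(\text{integral affine function}),
\end{equation}
with any branches of $\Lambda$. By \eqref{eq:li}, this class is invariant under integer translations of $x$. It does not change if one replaces $x_J=0$ by other integer values.

\begin{proposition}\label{prop:critical}
There are a finite union $S$ of cosets of $2\pi i\Z$, and constants $C>0$ and $\theta,\delta_0\in(0,1)$, such that the following holds for all potentials $V$, at all points.

(i) $|dV|\ge C^{-1}\min(1,\dist(V,S))$.

(ii) If $s\in S$ and $0<|V-s|\le\delta_0$, there is a tangent vector $\xi$ with
\begin{equation}\label{eq:xi}
dV(\xi)=V-s,\qquad|\xi|\le C,\qquad|\re\xi|\le C|V-s|^\theta.
\end{equation}

(iii) For $s\in S$, $2\pi\re s$ is the regulator of an element of $\mathcal B(\bar\Q)\otimes\Q$.
\end{proposition}

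\begin{proof}
Each face is treated in the same way, and one takes the union of the resulting sets $S$, shrinking $\delta_0$ as needed. So let $J=\emptyset$. The functions $q_j=\exp(d\cdot\partial_jV)$ do not depend on the choice of $V$. They are, up to sign, monomials in the $z_i$ and $1-z_j$, defined on
\[
U=\{z\in(\C^*)^n: z_j\ne1\text{ if }\varepsilon_j=1\}.
\]
Choose a smooth projective compactification $\bar U$ over $\bar\Q$, with normal crossing boundary, on which the $q_j$ are maps to $\mathbb P^1$. The set $\Sigma=\{q_1=\dots=q_n=1\}\subset\bar U$ is compact. Near it, use the principal logarithm to define the closed logarithmic one-form
\[
\vartheta=\sum_j\frac{\log q_j}d\;\frac{dz_j}{2\pi i\,z_j}.
\]
Its residues are locally constant, and vanish at points of $\Sigma$. Hence, on a small polydisc around $o\in\Sigma$, it has a holomorphic primitive $f$. The intersection of that polydisc with $U$ is connected. By analytic continuation and translation, all potentials with $dV=\vartheta$ on it agree up to $(2\pi i/d)\Z$, and we normalize $f$ to agree with them in the same sense. At points of $\Sigma$, the restriction of $df$ to the boundary stratum through that point (or to $U$) vanishes. So $f$ is locally constant on $\Sigma$, and
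\[
S=\bigcup_{o\in\Sigma}\big(f(o)+(2\pi i/d)\Z\big)
\]
is finite modulo $2\pi i$.

Suppose that $f$ is not constant near $o$. By resolution of singularities, a neighbourhood of $o$ is covered by the images of finitely many closed polydiscs, with coordinates $w$, on which
\[
f-f(o)=w^a,\qquad z_j=w^{b_j}\cdot\text{unit}\qquad(0\ne a\in\Z_{\ge0}^n,\;b_j\in\Z^n).
\]
At a point where $f\neq f(o)$, let $w_m$ be the smallest coordinate with $a_m>0$, and put $\xi=a_m^{-1}w_m\partial_{w_m}$. Then
\[
df(\xi)=f-f(o),\qquad dx_j(\xi)=\frac{b_{jm}}{2\pi i\,a_m}+O(|w_m|),\qquad |w_m|\le|f-f(o)|^{1/|a|}.
\]
The leading term of $dx_j(\xi)$ is imaginary, so this gives \eqref{eq:xi}.

Finitely many such neighbourhoods cover $\Sigma$. There is a $c_0>0$ such that whenever $|dV|<c_0$, the point $z$ lies in one of them and $dV=\vartheta$. At such a point, either $V\in S$ or \eqref{eq:xi} holds for some $s\in S$. This proves (i). Now take $2\delta_0$ smaller than the distances between points of $S$. In the situation of (ii), either we have just found $\xi$ for the given $s$, or $|dV|$ has a uniform positive lower bound. In the second case one can take $\xi=O(|V-s|)$.

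For (iii), let $D$ be the Bloch-Wigner function, with $D(0)=D(1)=D(\infty)=0$. From \eqref{eq:li},
\[
\re V=-\frac1{2\pi}\sum_j\varepsilon_jD(z_j)-\sum_j\im(x_j)\im(\partial_jV).
\]
We may assume that $o$ is a $\bar\Q$-point, and approach it along a curve in $U$ defined over $\bar\Q$. The last sum tends to zero, since $x_j$ grows logarithmically in the local parameter, while $\partial_jV$ vanishes to positive order. So $2\pi\re f(o)=-\sum\varepsilon_jD(z_j(o))$, where $z_j(o)$ is the limit along the curve.

In the function field of that curve, symmetry of the Hessian of $Q$ gives
\[
\sum z_j\wedge q_j=d\sum\varepsilon_j\,z_j\wedge(1-z_j)\quad\text{modulo torsion}.
\]
Apply the homomorphism which takes a function to its leading coefficient at $o$. The left side becomes zero, and so do the terms with $z_j(o)\in\{0,1,\infty\}$. The remaining terms say that $\sum\varepsilon_j[z_j(o)]$ lies in $\mathcal B(\bar\Q)\otimes\Q$.
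\end{proof}

\begin{example}
The Kashaev invariant of a trefoil is, up to a phase, $\sum_{k<N}\prod_{j\le k}(1-e^{2\pi ij/N})$. Here $Q=(x^2-x)/4$, and $V'=\log(1-z)$ has no zeros. Nevertheless, $S$ contains the limit $-\pi i/12$ of $V$ at $z=0$, as well as the value $0$ from the face $J=\{1\}$. These are the two exponentials which occur in the known expansion \cite{Zagier}. So neither the compactification nor the faces can be omitted.
\end{example}

\section{Finite-dimensional models}\label{sec:models}

\subsection{The construction}
Fix $K\geq1$. For each $j$ we introduce a finite set $A_j$ of indices $a$, each with an affine function $u_a$ of $x=x_j$ and a sign $\sigma_a$. The first four are
\[
(u_a,\sigma_a)=(x,+),\;(u_2,+),\;(x,-),\;(1-x,-),\qquad
u_2=\begin{cases}x&\varepsilon_j=1,\\1-x&\varepsilon_j=0.\end{cases}
\]
If $\varepsilon_j=1$ we add $(x+m,+)$ and $(m+1-x,-)$ for $m=1,\dots,K$, and refer to those as $a>4$. Put $e_a=\sigma_a\,du_a/dx=\pm1$. At each integer $|m|\le K$, the $e_a$ with $u_a(m)=0$ add up to $\varepsilon_j$. Therefore
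\[
G_j(x)=\varepsilon_j\Lambda(x)-\sum_{a\in A_j}\sigma_a(u_a\log u_a-u_a)
\]
extends holomorphically from $(0,1)$ to the strip $|\re x|<K/2$. The function $G_j''$ is bounded on that strip.

Take variables $v_a$, and write $y_a=e^{v_a}$, $P_j=\sum_{a\in A_j}e_av_a$. Divide $\C^{A_j}$ by the lattice
\[
L_j=\{v\in(2\pi i\Z)^{A_j}:P_j(v)=0\}.
\]
Define $r$ and $p$ by
\begin{equation}\label{eq:rp}
p=-\sum_{a\le4}e_av_a,\qquad y_3=r\,y_1y_2^{\varepsilon_j}e^p,\qquad y_4=r\,y_2^{1-\varepsilon_j}.
\end{equation}
Then $y_1,y_2,r,(y_a)_{a>4}$ and $P_j$ are coordinates on $\C^{A_j}/L_j$. Let $B_j$ be the partial compactification in which $y_1$ and $y_2$ are allowed to vanish. Our model is
\begin{equation}
\begin{aligned}
X_K&=\{x\in\C^n:|\re x_j|<K/2\}\times B_1\times\dots\times B_n\times\{|\tau|<K\},\\
F&=2\pi iQ(x)+\sum_jG_j(x_j)+\sum_a\sigma_a(u_av_a-y_a)-\tau .
\end{aligned}
\end{equation}
The \emph{walls} of $X_K$ are the hypersurface $\tau=0$, and the hypersurfaces $y_1=0$, $y_2=0$ in each $B_j$. For each $j$, the terms $a\le4$ of $F$ add up to
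\begin{equation}\label{eq:block}
-px_j-\log r-y_1-y_2+y_3+y_4.
\end{equation}
It follows that $F$ is a holomorphic map $X_K\to\C/2\pi i\Z$. The $\partial_{v_a}$ extend to commuting complete vector fields tangent to the walls, and $\partial_{v_a}F=\sigma_a(u_a-y_a)$. Consider the symbol and the top degree form
\begin{equation}\label{eq:alpha}
\alpha=\exp\Big(2\pi i(b(x)+ch)+\sum_j\varepsilon_j\Theta_{>K}(x_j,h)\Big)\,dx\wedge\bigwedge_ae^{v_a/2}dv_a,\qquad\omega=d\tau\wedge\tilde\alpha .
\end{equation}
They are invariant under $L_j$, because a vector in $L_j/2\pi i$ has even coordinate sum. The factors with $a\le4$ multiply to $\pm e^{p/2}\,dy_1\wedge dy_2\wedge dr\wedge dp$. By this and Lemma \ref{lem:gamma}(ii), $\omega$ is holomorphic on all of $X_K$.

\subsection{The sum as an exponential integral}

\begin{proposition}\label{prop:integral}
For every $R>0$ there is a $B$ with the following property. For every $K>2B$ there is a compact chain $\Gamma$ in $X_K$, on which $|x|,|\tau|,\re F\le B$, whose boundary lies in the union of the walls and $\{\re F\le-R\}$, and such that
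\[
Z(N)=\mathrm{const}\cdot N^{\kappa}\int_\Gamma e^{NF}\omega+O(e^{-RN})\qquad\text{for some }\kappa\in\half\Z .
\]
\end{proposition}

\begin{proof}
Put $\gamma(u)=(2\pi)^{-1/2}N^{-Nu}\Gamma(Nu+\half)$ and $g_j=\prod_{a\le4}\gamma(u_a)^{\sigma_a}$. By Lemma \ref{lem:gamma}(i), the summand of \eqref{eq:cube} is $f(x)\prod_jg_j(x_j)$, where
\begin{equation}\label{eq:f}
f=N^{\sum\varepsilon_j/2}\,e^{N(2\pi iQ+\sum G_j)}\;e^{2\pi i(b+c/N)+\sum\varepsilon_j\Theta_{>K}(x_j,1/N)}\prod_{a>4}\gamma(u_a)^{\sigma_a}.
\end{equation}
The function $f$ does not depend on $K$. It is holomorphic near $\Delta^n$ and $O(e^{CN})$ there. At the summation points, the $g_j$ are also $O(e^{CN})$.

\emph{Step 1: Fourier inversion.} We use a good contour in the sense of Sj\"ostrand \cite{Sj}. For $x\in\Delta$, let $x^\flat$ be the nearest point of $[0,1]$. Set $p=\lambda\,\overline{(x-x^\flat)}$, for a constant $\lambda>0$. By convexity,
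\begin{equation}\label{eq:convex}
\re p(x'-x)\le-\lambda|x-x^\flat|^2\qquad\text{for all }x'\in[0,1].
\end{equation}
In one variable, $e^{Np(x'-x)}f(x)\,dx\wedge dp$ is the differential of $e^{Np(x'-x)}f(x)\,dx/N(x-x')$. Applying Stokes in each variable, we get for $x'\in[0,1]^n$ that
\[
f(x')=\pm\Big(\frac N{2\pi i}\Big)^n\int_{\Delta^n}e^{N\sum p_j(x'_j-x_j)}f(x)\,dx\wedge dp+O(e^{(C-\lambda/4)N}).
\]
Choose $\lambda$, independently of $K$, so that the resulting error in $Z(N)$ is $O(e^{-RN})$.

\emph{Step 2: summation.} The sum over $k$ now factorizes. For each $j$ we have, with $x'=(k+\half)/N$,
\[
\sum_{k=0}^{N-1}g_j(x')e^{Npx'}=\frac{N^2}{2\pi i}\int_0^\infty\!\!\int_0^\infty\!\!\oint e^{N(-\log r-y_1-y_2+y_3+y_4)}e^{p/2}\,dr\,dy_1\,dy_2,
\]
where $y_3,y_4$ are as in \eqref{eq:rp}. To see this, take the residue in $r$, expand by the binomial theorem, and integrate each monomial in $y_1,y_2$. The exponent, together with the term $-px_j$ from Step 1, is \eqref{eq:block}. We use the circle
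\[
|r|=\big(1+y_1y_2^{\varepsilon_j}|e^p|+y_2^{1-\varepsilon_j}\big)^{-1}.
\]
By \eqref{eq:convex} for $x'=0,1$, the real part of \eqref{eq:block} is then at most $C-\half(y_1+y_2)-\lambda|x_j-x_j^\flat|^2$.

\emph{Step 3: the other factors.} For $a>4$ we have $\re u_a\ge\half$ on $\Delta$. The Euler and Hankel integrals give
\[
\gamma(u_a)^{\sigma_a}=\mathrm{const}\cdot\sqrt N\int e^{N\sigma_a(u_av_a-y_a)}e^{v_a/2}\,dv_a,\qquad v_a=\log u_a+w_a.
\]
Here $w_a$ runs over the steepest descent contour through $0$ on which $\sigma_a(e^{w}-1-w)\ge0$. Finally, by Lemma \ref{lem:gamma}(ii), the second exponential in \eqref{eq:f} is $N$ times the Laplace integral of its Borel transform over $\tau\ge0$.

Altogether, the integrand is $e^{NF}\omega$. On the domain of integration,
\[
\re F\le C-\lambda\sum_j|x_j-x_j^\flat|^2-\half\sum_j(y_1+y_2)-\half\sum_{a>4}|e^{w_a}-1-w_a|-\tau .
\]
The constant $C$ is independent of $K$ and $\lambda$, because $G_j+\sum_{a>4}\sigma_a(u_a\log u_a-u_a)$ does not depend on $K$. Increase $\lambda$ so that $\lambda/4>R+C$. Truncate at $\tau=R+C+1$, and at sufficiently large values of $y_1,y_2,|w_a|$. This gives $\Gamma$.
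\end{proof}

\subsection{Parallel transport}
Given $K$, $B'$ and $\delta\in(0,1)$, let $\mathcal U\subset X_K$ be the set where
\[
|x|\le B',\qquad|\re x_j|\le K/2-1,\qquad\dist(F,S)\ge\delta .
\]
Call a smooth vector field on $\mathcal U$ \emph{admissible} if it is a combination of $\partial_{x_j},\partial_{v_a},\partial_\tau$ with bounded coefficients, and the last coefficient vanishes near $\tau=0$. Its flow preserves the walls, and cannot escape to infinity in the $B_j$ in finite time.

\begin{lemma}\label{lem:fields}
There is a constant $C$, independent of $K$, $B'$ and $\delta$, such that the following holds.

(i) There is an admissible $Y$ with $dF(Y)=1$ and $|Y_x|+|Y_\tau|\le C/\delta$.

(ii) On the part of $\mathcal U$ where $|F-s|\le\delta_0$, for $s\in S$, there is an admissible $Y'$ with $dF(Y')=F-s$, $|Y'_x|\le C$, and $|\re Y'_x|+|Y'_\tau|\le C|F-s|^\theta$.
\end{lemma}

\begin{proof}
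The conditions are convex. By a partition of unity, it suffices to satisfy them pointwise, with strict inequalities. Where $|\tau|$ or some $|\partial_{v_a}F|$ exceeds a fixed threshold, we use a multiple of $\partial_\tau$ or $\partial_{v_a}$. We claim that if the threshold is small enough, one can use the $\partial_{x_j}$ alone at all other points.

Otherwise, there is a sequence of points of $\mathcal U$ where this fails, and along which $\tau\to0$ and $u_a-y_a\to0$. The derivatives $\partial_{x_j}F$ are bounded along it, since a large derivative would provide the required vector. Hence the $P_j$ are bounded. Pass to a subsequence along which $x\to x^*$. For the purpose of computing limits of $F$ and $\partial_xF$, we may move the points slightly off the walls. Let $J$ be the set of those $j$ such that $u_a(x_j^*)=0$ for some $a\in A_j$.

For $j\notin J$ we have $v_a=\log u_a+2\pi i\,n_a+o(1)$, with fixed local branches of the logarithm. The class of $(2\pi i\,n_a)$ modulo $L_j$ is determined by the bounded integer $\sum e_an_a$, so we may assume that the $n_a$ are constant. Then the $j$-th part of $F$ converges, together with its $x_j$-derivative, to $\varepsilon_j\Lambda$ plus $2\pi i$ times an integral affine function.

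For $j\in J$, let $A_j^0=\{a:u_a(x^*_j)=0\}$. Using $L_j$, we arrange that $n_a=0$ for $a\notin A_j^0$. Then $\sum_{A_j^0}e_av_a$ is bounded, and therefore
\[
\sum_{a\in A_j^0}\sigma_a(u_av_a-y_a)=(x_j-x_j^*)\sum_{a\in A_j^0}e_av_a-\sum_{a\in A_j^0}\sigma_ay_a\longrightarrow0 .
\]
So the $j$-th part of $F$ converges, modulo $2\pi i$, to $\varepsilon_j\Lambda(x_j^*)\in\pi i\Z$.

We have found a potential $V$ on the face $J$ such that $F\to V(x^*)$, and $\partial_{x_j}F\to\partial_jV(x^*)$ for $j\notin J$. Take the vector supplied by Proposition \ref{prop:critical}, and rescale it by a factor which tends to $1$. With a constant larger than the one in that Proposition, this contradicts the choice of sequence.
\end{proof}

\section{The regularity theorem}\label{sec:regularity}

\subsection{Near the critical locus}
In this subsection $K$ is fixed, and we restrict to $|\re x_j|<K/2-1$. The imaginary parts of the $x_j$ are unbounded.

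\subsubsection{Coordinates}
At a given point, call $j$ \emph{near} if $|\im x_j|<2$, and \emph{far} if $|\im x_j|>1$. For far $j$ and $y_a/u_a$ close to $1$, put $w_a=\log(y_a/u_a)$, and define Morse coordinates $\eta_a$ by
\[
\half\eta_a^2=\sigma_au_a(e^{w_a}-1-w_a).
\]
The $j$-th part of $F$ is then, modulo $2\pi i$,
\begin{equation}\label{eq:far}
\varepsilon_j\Lambda(x_j)+2\pi i\,\nu_jx_j-\half\sum_{a\in A_j}\eta_a^2,
\end{equation}
with $\Lambda$ as in \eqref{eq:li} and a locally constant $\nu_j\in\Z$. Write $\phi_j=\partial_{x_j}F$. For far $j$, the derivative of $F$ at fixed $\eta$ is $\phi_j'=\phi_j-\sum e_aw_a$.

Take a small $\delta_1>0$. Let $\cN\subset X_K$ be the open set where $|\tau|<\delta_1$, and where each $j$ satisfies one of the following conditions:
\begin{itemize}
\item $j$ is near, $|\phi_j|<\delta_1$, and $|y_a-u_a|<\delta_1$ for $a\in A_j$. We then use the functions $x_j,\phi_j,y_1,y_2,r,(y_a)_{a>4}$.
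\item $j$ is far, $|\phi_j'|<\delta_1$, and $|\eta_a|<\delta_1$ for $a\in A_j$. We then use the functions $\re x_j,|z_j|,\phi_j',(\eta_a)$.
\end{itemize}
This covers $\cN$ by finitely many charts. Each of them is embedded into Euclidean space by the listed functions together with $\tau$.

\begin{lemma}\label{lem:subanalytic}
These charts make $\cN$ a subanalytic manifold, on which $e^F$ and the walls are subanalytic.
\end{lemma}

\begin{proof}
Since $\re x$ is bounded, $e^{2\pi i\beta x_j}$ is subanalytic in our coordinates for every $\beta\in\Q$. For near $j$,
\begin{equation}\label{eq:pj}
P_j=\phi_j-2\pi i\,\partial_jQ-G_j'(x_j).
\end{equation}
Hence $e^{P_j/2}$, the form $dP_j$, and all the $y_a$ are subanalytic. For far $j$, the only relation between our functions is $e^{\phi_j'}=e^{2\pi i\partial_jQ}(2\sin\pi x_j)^{\varepsilon_j}$. So the charts have subanalytic images. The transitions occur where $1<|\im x_j|<2$, and are analytic in bounded variables.

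It remains to consider $e^F$. Work in one chart, with the signs of $\im x_j$ fixed for far $j$. Let $\bar Q$ be the result of adding to $Q$ the polynomial terms which \eqref{eq:li} contributes for far $j$. Write $\equiv$ for equality up to bounded subanalytic functions and logarithms of subanalytic functions. By \eqref{eq:block}, \eqref{eq:far} and \eqref{eq:pj},
\[
F\equiv2\pi i\Big(\bar Q+\sum_{\text{far}}\nu_jx_j\Big)+\sum_{\text{near}}x_jP_j\equiv2\pi i\Big(\bar Q-\sum_{\text{near}}x_j\partial_j\bar Q+\sum_{\text{far}}\nu_jx_j\Big).
\]
In the last expression, the products of a near and a far variable cancel. For far $j$,
\[
2\pi i(\partial_j\bar Q+\nu_j)=\phi_j'-\varepsilon_j\log(1-z_j^{\pm1})
\]
is bounded and subanalytic. As $\re x$ is bounded, $\nu_j$ is subanalytic and takes finitely many values. Let $H$ be the Hessian of $\bar Q$ in the far variables. It follows that $Hx_{\rm far}$ is bounded and subanalytic. The same is then true for $x_{\rm far}\cdot Hx_{\rm far}$, which is a quadratic function of $Hx_{\rm far}$. What is left is $2\pi i$ times a rational linear function of $x_{\rm far}$. So $F\equiv0$.
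\end{proof}

\subsubsection{Changing the form}
The form $\omega$ is not subanalytic, since for far $j$ it involves $1/u_a$, which behaves like $1/\log z_j$. This dependence disappears in cohomology.

\begin{lemma}\label{lem:form}
If $\delta_1$ is small, there are $C^1$ forms $\omega',\omega''$ on $\cN$, whose pullbacks to the walls vanish, such that $\omega'$ is subanalytic and
\[
d\omega'=0,\qquad dF\wedge\omega'=0,\qquad\omega-\omega'=dF\wedge d\omega''.
\]
\end{lemma}

\begin{proof}
Write $F=F_0-\tau$. On symbols with values in forms, take the differential $d_h=h\,d+dF_0\wedge$, and put $I\beta=\int_0^\tau\tilde\beta$. Since $I\beta$ is the Borel transform of $h\beta$,
\begin{equation}\label{eq:chainmap}
dI(d_h\beta)=d\tau\wedge dI\beta-dF_0\wedge dI\beta=-dF\wedge dI\beta .
\end{equation}
We have $d_h\alpha=0$ and $\omega=dI\alpha$. We will find $\beta$ such that $\alpha'=\alpha-d_h\beta$ has the required behaviour at infinity, and set $\omega'=dI\alpha'$, $\omega''=-I\beta$. The three equations then follow from \eqref{eq:chainmap}.

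All our forms will be multiples of $dx=dx_1\wedge\dots\wedge dx_n$, so we compute modulo the $dx_j$. Then $d_h$ is the tensor product of differentials for the individual $j$, and $\alpha$ is $e^{2\pi i(b+ch)}dx$ times the product of
\[
\alpha_j=e^{\varepsilon_j\Theta_{>K}(x_j,h)}\bigwedge_{a\in A_j}e^{v_a/2}dv_a .
\]
For far $j$, rewrite this as
\[
\alpha_j=e^{\varepsilon_j\Theta(x_j,h)}\bigwedge_{a\in A_j}g_a\,d\eta_a,\qquad g_a=e^{-\sigma_a\mu(u_a/h)}\,e^{v_a/2}\,\frac{\partial v_a}{\partial\eta_a}.
\]
Up to a locally constant sign, $g_a$ is a symbol depending holomorphically on small $\eta=\eta_a$ and on $u_a^{-1/2}$ in the closed unit disc. With $Tg=(g(\eta)-g(0))/\eta$, we have
\[
g_a=c_a+(h\partial_\eta-\eta)\beta_a,\qquad
\beta_a=-\sum_{k\ge0}h^k\,T(\partial_\eta T)^kg_a,\qquad c_a=\sum_{k\geq0}h^k\big((\partial_\eta T)^kg_a\big)(0).
\]
On passing to a smaller disc, Cauchy's inequalities bound $(\partial_\eta T)^k$ by $C^kk!$. So $\beta_a$ is a symbol, with a radius of convergence that is uniform in $x_j$. The series $c_a$ is the formal Gaussian mean of $g_a$. By Stirling's formula for the Euler or Hankel integral, it is independent of $h$ and $u_a$.

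It follows that $\alpha_j=\alpha_j^0+d_h\beta_j$ for some symbol $\beta_j$, where $\alpha_j^0=e^{\varepsilon_j\Theta}\bigwedge c_a\,d\eta_a$. Take a piecewise polynomial $C^3$ function $\chi$ of $|\im x_j|$, which is $0$ below $4/3$ and $1$ above $5/3$. Replace each $\alpha_j$ by $\alpha_j-d_h(\chi\beta_j)$. By the Leibniz rule, this changes $\alpha$ by a term $d_h\beta$.

Near the walls of $B_j$ we have $\chi=0$, so every term of $\alpha'$ and $\beta$ still contains the factor $dy_1\wedge dy_2$. Together with the definition of $I$, this gives the vanishing on the walls. Where $|\im x_j|\ge5/3$, the new factor is $\alpha_j^0$, which is analytic in $z_j^{\pm1}$ by Lemma \ref{lem:gamma}(iii). Where $|\im x_j|\le2$, it is made of subanalytic forms and symbols on compact sets. Hence $\omega'$ is subanalytic.
\end{proof}

\subsection{Periods}
By a \emph{kernel} we mean a multivalued holomorphic function $E$ on $(\C/2\pi i\Z)\setminus\{0\}$, all of whose branches are of Nilsson type at $0$.

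\begin{proposition}\label{prop:periods}
Fix $B,R$, and a path $\gamma$ in $\{\re t>2-R\}\setminus S$ starting at $t_0$. For all sufficiently large $K$, the following holds. Let $\Gamma$ be a compact chain in $X_K\setminus\{F=t_0\}$, equipped with a branch of $E(t_0-F)$ for some kernel $E$. Suppose that $|x|,|\tau|\le B$ on $\Gamma$, and that its boundary lies in the union of the walls and $\{\re F\le-R\}$. Then
\[
\varphi(t)=\int_\Gamma E(t-F)\,\omega
\]
continues analytically along $\gamma$. If the endpoint $t_*$ of $\gamma$ satisfies $|t_*-s|<\delta_0/2$ for some $s\in S$, the continuation is of Nilsson type at $s$.
\end{proposition}

\begin{proof}
The integrand is closed, and its pullback to the walls is zero. By Stokes, one obtains the analytic continuation of $\varphi$ by moving $\Gamma$ along with $t$, provided that it avoids $\{F=t\}$, the walls are preserved, and the rest of the boundary stays fixed.

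\emph{Step 1: following the path.} Take $\delta<1$ with $2\delta<\dist(\gamma,S)$. Let $\chi$ be a cutoff function supported in the $\delta$-disc, and equal to $1$ near $0$. Move $\Gamma$ by the time-dependent field $\dot\gamma\,\chi(F-\gamma)\,Y$, with $Y$ from Lemma \ref{lem:fields}(i). The moving fibre $\{F=\gamma\}$ is invariant, so $\Gamma$ never meets it. The variables $x,\tau$ move by at most $C\cdot\mathrm{length}(\gamma)/\delta$. That bound is independent of $K$ and $B'$, so the flow exists if those are large. This proves the first statement.

\emph{Step 2: approaching $s$.} Continue along $t=s+e^{-\lambda}(t_*-s)$, with time variable $\lambda\geq0$. Use the field $-Y'$ from Lemma \ref{lem:fields}(ii), multiplied by a cutoff function of $|F-s|/|t-s|$, which is supported in $[\half,2]$ and equals $1$ near $1$. Then $|x|$ grows at most linearly in $\lambda$. The total displacement of $\re x$ and $\tau$ is at most
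\[
C\int_0^\infty(\delta_0e^{-\lambda})^\theta\,d\lambda<\infty .
\]
Hence there is a single $K$ for which we can get arbitrarily close to $s$, while keeping $|\re x_j|<K/2-3$ and $|\tau|<K/3$ on the chain. We fix such a $K$, and the corresponding set $\cN$.

\emph{Step 3: localization.} This is a deformation argument in the manner of Gromoll-Meyer \cite{GM}. Write $\mathbf e_i$ for the vector fields $\partial_{x_j}$, $(1+|x_j|^2)^{-1/4}\partial_{v_a}$ ($a\in A_j$) and $\tau\partial_\tau$, and set $\Psi=\sum|\mathbf e_iF|^2$. On $\{\Psi\le1\}$ we have $y_a=O(1+|x_j|)$. Since $G_j''$ is bounded, the derivatives of $\Psi$ along the $\mathbf e_i$ and $\bar{\mathbf e}_i$ are bounded there. Choose $\delta_2<1/3$ so that $\{\Psi<3\delta_2\}\subset\cN$.

Suppose that Step 2 has been carried out up to a point $t_1$. Flow for a short time $\delta_3$ along
\[
\chi(\Psi)\,\frac{F-t_1}{|F-t_1|}\;\frac1\Psi\sum_i\overline{\mathbf e_iF}\;\mathbf e_i .
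\]
Here $\chi=0$ for $\Psi\le\delta_2$ and $\chi=1$ for $\Psi\ge2\delta_2$, and we cut off the field between $|F-t_1|=\half$ and $|F-t_1|=1$. The coefficients are bounded by $\delta_2^{-1/2}$, and $|F-t_1|$ never decreases. A trajectory which stays in $\{\Psi\ge2\delta_2\}$ ends with $|F-t_1|\ge\delta_3$. Any other trajectory ends in $\{\Psi<3\delta_2\}$, provided that $\delta_3$ is small. This $\delta_3$ can be chosen independently of $t_1$.

Assume that $|t_1-s|<\delta_3/4$. After subdivision, the resulting chain is $\Gamma'+\Gamma''$, where
\[
\Gamma'\subset\cN_{t_1}:=\cN\cap\{|F-s|<\delta_3/2,\;F\ne t_1\},\qquad\Gamma''\subset O:=\{|F-s|>\delta_3/3\}.
\]
The boundary of $\Gamma'$ lies in the union of the walls and $O$. Compact chains in $O$ contribute functions which are holomorphic at $s$, so we can discard $\Gamma''$. By Lemma \ref{lem:form},
\[
E(t-F)(\omega-\omega')=-d\big(E(t-F)\,dF\wedge\omega''\big).
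\]
For the same reason, we can therefore replace $\omega$ by $\omega'$ on $\Gamma'$.

\emph{Step 4: integration.} Parametrize the radial segment as $t(\rho)$, where $\rho=|t-s|$. By Lemma \ref{lem:subanalytic}, the sets $\cN_{t(\rho)}$ form a subanalytic family. By Hardt's theorem, this family is subanalytically trivial over some interval $(0,\rho_0]$, compatibly with the walls and $O$. The family does not depend on $t_1$, so we may take $\rho_0<\delta_3/4$ and $t_1=t(\rho_0)$.

Using a triangulation, replace $\Gamma'$ by a compact subanalytic chain in the same relative homology class, with coefficients in the local system spanned by the branches of $E$. Transport it by the trivialization. To keep the boundary in $O$ fixed, add the track swept out by that part of the boundary. We get a subanalytic family of compact chains $\Gamma'_\rho$ with
\[
\varphi(t(\rho))=\int_{\Gamma'_\rho}E(t(\rho)-F)\,\omega'+(\text{holomorphic at }s).
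\]
On each simplex of this family, a continuous argument of $t(\rho)-F$ is subanalytic. By \eqref{eq:nilsson}, $E(t(\rho)-F)$ is constructible there. Hence the integral is a constructible function of $\rho$, and has the form \eqref{eq:nilsson} by Section \ref{subsec:conv}(b). That identity extends from the ray by analytic continuation.
\end{proof}

\section{Applications}

\subsection{Three-manifolds and knots}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take a half-integer power of $N$ times a sum \eqref{eq:cube}, and let $S$ be as in Proposition \ref{prop:critical}. Given a path in $\C\setminus S$, choose $R$ so that it lies in $\{\re t>2-R\}$. Take $B$ from Proposition \ref{prop:integral}, and extend the path so that it starts in $\{\re t>B\}$. For all large $K$, the transform of our sequence is
\[
\mathrm{const}\cdot\int_\Gamma E(t-F)\,\omega+(\text{holomorphic for }\re t>-R),\qquad E(u)=\sum_{N\ge1}N^\kappa e^{-Nu},
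\]
for some $\kappa\in\half\Z$. The polylogarithm $E$ is a kernel: near $0$, each of its branches is a holomorphic function plus a multiple of $u^{-\kappa-1}$, or of $u^{-\kappa-1}\log u$ if $\kappa$ is a negative integer. Proposition \ref{prop:periods} gives parts (i) and (ii) of the Conjecture. The statement about regulators is Proposition \ref{prop:critical}(iii).

It remains to check that the two invariants are $q$-hypergeometric sums. The colored Jones polynomial of a link diagram is an $R$-matrix state sum \cite[\S2--3]{KM}. The states are integer points in a polytope, whose inequalities are affine in the colors. Each crossing contributes a quadratic phase times a quotient of factorials $\{\ell\}!$, where $\ell$ is affine and $0\le\ell<N$ for colors $\le N$. Cups and caps contribute linear phases.

The Kashaev invariant is such a sum, for a $(1,1)$-tangle of color $N$ \cite{MM}. If $M$ is obtained by surgery on a link with $m$ components, then $\RT_N(M)$ is the sum over colors $1\le c_i<N$, with weights $\prod_i\sqrt{2/N}\sin(\pi c_i/N)$, times a framing phase \cite[\S1]{KM}. Writing each sine as a difference of two exponentials gives the form \eqref{eq:general}.
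\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:rt} and \ref{cor:knot}]
Let $g=\limsup N^{-1}\log|Z(N)|$, and suppose that $g>-\infty$. As a power series in $e^{-t}$, the function $\hat Z$ has radius of convergence $e^{-g}$. On the circle of convergence, its singularities form a nonempty finite set, coming from points $s\in S$ with $\re s=g$. Each of them has the form \eqref{eq:nilsson}.

By the transfer theorem \cite{FO}, each singularity contributes $e^{Ns}$ times a Nilsson series to the asymptotics of $Z(N)$. That series is nonzero, since the leading non-holomorphic term of \eqref{eq:nilsson} produces a nonzero leading term. This proves Corollary \ref{cor:knot}.

For $\RT_N(M)$, unitarity of the TQFT, applied to a Heegaard splitting, gives a polynomial bound in $N$ \cite{Turaev}. So $g\le0$. If $g=0$ we have obtained the required expansion, and if $g<0$ it holds with all $\Phi_j=0$.
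\end{proof}

\subsection{Perturbative series}\label{subsec:perturbative}
Take all $\varepsilon_j=1$. Let $x^0\in(\C\setminus\Z)^n$ be a nondegenerate critical point of a branch of $V=2\pi iQ+\sum\Lambda(x_j)$, with value $s_0$. Formal Gaussian integration at $x^0$ defines a series $\Phi\in\C[[h]]$,
\begin{equation}\label{eq:dg}
\int\exp\Big(V(x)/h+2\pi i(b(x)+ch)+\sum_j\Theta(x_j,h)\Big)dx=h^{n/2}e^{s_0/h}\,\Phi(h).
\end{equation}
Up to elementary factors, and with $\hbar=2\pi ih$, the series of \cite{DG} have this form. In that case $Q$ is determined by the Neumann-Zagier matrices of an ideal triangulation.

\begin{proof}[Proof of Theorem \ref{th:pert}]
For large $K$, consider the point of $X_K$ where $x=x^0$, $\tau=0$ and $v_a=\log u_a$, with logarithms that match the given branch of $V$. Near it, $F=V(x)-\half\sum\eta_a^2-\tau$. Integrating out $\tau$ and the $\eta_a$ formally turns $e^{F/h}\omega$ into the integrand of \eqref{eq:dg}, up to a constant and a power of $h$.

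Put $m=\dim X_K-1$. Let $\pi(u)$ be the period of $\omega/dF$ over the vanishing cycle in $\{F=s_0-u\}$, relative to the wall $\tau=0$. Writing $\Phi=\sum\Phi_kh^k$, the previous observation says that
\[
\pi(u)=\mathrm{const}\cdot\sum_k\frac{\Phi_k\,u^{m/2+k}}{\Gamma(m/2+k+1)}.
\]
So $\tilde\Phi$ is a constant multiple of the Riemann-Liouville derivative of $\pi$ of order $m/2$. Explicitly, for small $\zeta>0$,
\[
\tilde\Phi(\zeta)=\mathrm{const}\cdot\int_\Gamma(s_0-\zeta-F)^{-1-m/2}\,\omega .
\]
Here $\Gamma$ is the cycle, with twisted coefficients, swept out by the vanishing cycles over a loop which starts at $s_0$ and goes once around $s_0-\zeta$. Since the $|u_a(x^0)|$ have a positive lower bound, both $\zeta$ and the bounds for $x,\tau$ on $\Gamma$ can be chosen independently of $K$. Proposition \ref{prop:periods} now applies, and shows that the singularities of $\tilde\Phi$ lie in $s_0-S$ and are of Nilsson type.
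\end{proof}

\end{document}
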